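# Quasiconvexity in arbitrary hyperbolic extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\to H\to G\to Q\to 1$ be an exact sequence of infinite hyperbolic groups. Mj and Rafi proved that finitely generated infinite-index subgroups of $H$ are quasiconvex in $G$ when $H$ is a free or surface group and $Q$ is convex cocompact. We determine which finitely generated subgroups of $H$ are quasiconvex with no further hypothesis. All distortion comes from finitely many conjugacy classes of quasiconvex sub-extensions, and quasiconvexity is equivalent to finite height. We also prove the converse of the Mj–Rafi theorem. As a consequence, if $H$ is free and every infinite-order element of $Q$ is fully irreducible, then $Q$ is convex cocompact.

## 1. Introduction

A *hyperbolic extension* is an exact sequence
$$1\to H\to G\xrightarrow{\ \pi\ } Q\to 1$$
of infinite hyperbolic groups. It has the *Scott–Swarup property* if every finitely generated infinite-index subgroup of $H$ is quasiconvex in $G$. When $H$ is a closed surface group or a free group, we call $Q$ *convex cocompact* if its orbit map to the curve graph, respectively the free factor graph, is a quasi-isometric embedding.

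### Previous results

The Scott–Swarup property is known in the following cases.

- $H$ is a closed surface group. This is due to Scott–Swarup [SS] for $Q=\mathbb Z$ and to Dowdall–Kent–Leininger [DKL] in general. Here $Q$ is automatically convex cocompact [FM, KeL].
- $H$ is free and $Q$ is convex cocompact. This is due to Mitra [M3] for $Q=\mathbb Z$ (see also [KL]), and to Mj–Rafi [MR] and Dowdall–Taylor [DT2] in general.

In these two cases, Mj and Sardar [MS2] extended the conclusion to infinite-index quasiconvex subgroups $K$ of $\pi^{-1}(Q_1)$, where $Q_1\le Q$ is quasiconvex. For general extensions they showed that distortion of such a $K$ comes from a finitely generated distorted subgroup of $K\cap H$. Ghosh [Gh] gave conditions for quasiconvexity in free group extensions in terms of laminations.

There are many hyperbolic extensions of free groups that are not convex cocompact [U], and the Scott–Swarup property can fail for them. Dowdall and Taylor [DT2] characterized the convex cocompact ones by a uniform bound on the widths of all elements lying in proper free factors.

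### New results

Write $L\preceq K$ if $L\cap K$ has finite index in $L$. A subgroup $K\le G$ has *finite height* if there is $n$ such that $\bigcap_{i=1}^n g_iKg_i^{-1}$ is finite whenever the cosets $g_iK$ are distinct.

Call a finitely generated subgroup of $H$ *minimally distorted* if it is not quasiconvex in $G$ but all its finitely generated infinite-index subgroups are. An *atom* is the commensurator in $G$ of a minimally distorted subgroup. If the Scott–Swarup property holds, the only atom is $G$.

**Theorem A.** *Consider any hyperbolic extension.*

1. *There are finitely many conjugacy classes of atoms. Each atom $A$ is quasiconvex in $G$, its image $\pi(A)$ is quasiconvex in $Q$, and $1\to A\cap H\to A\to\pi(A)\to1$ is a hyperbolic extension with the Scott–Swarup property.*
2. *Let $K$ be a finitely generated subgroup of $H$ or, more generally, a quasiconvex subgroup of $\pi^{-1}(Q_1)$ for some quasiconvex $Q_1\le Q$. The following are equivalent:*
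   - *(a) $K$ is not quasiconvex in $G$;*
   - *(b) $K$ has infinite height in $G$;*
   - *(c) some atom $A$ satisfies $A\cap H\preceq K$ and $A\not\preceq K$.*

For $K\le H$ the condition $A\not\preceq K$ is automatic. So $K$ is distorted exactly when it virtually contains the fibre of an atom. The next theorem shows that atoms are essentially the extensions treated by Mj and Rafi.

**Theorem B.** *For a hyperbolic extension with $H$ free, the following are equivalent:*

1. *the Scott–Swarup property holds;*
2. *every proper free factor of $H$ is quasiconvex in $G$;*
3. *every infinite-order element of $Q$ acts as a fully irreducible outer automorphism;*
4. *$Q$ is convex cocompact.*

*An arbitrary hyperbolic extension has the Scott–Swarup property if and only if $H$ has a finite-index subgroup $H_0\lhd G$ which is a free or closed surface group, with $G/H_0$ convex cocompact.*

The implication $(4)\Rightarrow(1)$ is the Mj–Rafi theorem. To my knowledge, $(3)\Rightarrow(1)$ and $(1)\Rightarrow(4)$ are new. Combined with [DT1], they give the following characterization. *A finitely generated $\Gamma\le \mathrm{Out}(\mathbb F_r)$, $r\geq 3$, is convex cocompact and purely atoroidal if and only if its preimage in $\mathrm{Aut}(\mathbb F_r)$ is hyperbolic and all its infinite-order elements are fully irreducible.*

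**Corollary C.** *Fix any hyperbolic extension.*

1. *If $K\le G$, the group $K\cap H$ is finitely generated, and $\pi(K)$ is quasiconvex in $Q$, then $K$ is quasiconvex in $G$ if and only if it has finite height.*
2. *A finitely generated $K\le H$ fails to be quasiconvex in $G$ if and only if some infinite finitely generated $L\le K$ is normalized by an element $t$ with $\pi(t)$ of infinite order.*
3. *It is decidable whether a finite subset of $H$ generates a quasiconvex subgroup of $G$.*

Swarup asked whether finitely presented subgroups of finite height in hyperbolic groups are quasiconvex (see [M4]). Part 1 answers this for the subgroups it covers. We make no claim about arbitrary finitely presented subgroups of $G$.

The main new step is Proposition 3.3. It turns a leaf of an ending lamination into a subgroup with a large normalizer and, up to conjugacy, generators of uniformly bounded length.

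### Results used

Besides standard hyperbolic geometry [BH], we use the following. Throughout, $Q_1\le Q$ is quasiconvex and $G_1=\pi^{-1}(Q_1)$. Note that $H$ is nonelementary, since a two-ended subgroup of $G$ has finite index in its normalizer.

**(R1)** $H$ is virtually a free product of closed hyperbolic surface groups and free groups. This goes back to Paulin and Rips–Sela; see [LMM, Theorem 1.1]. Consequently every finitely generated subgroup of $H$ is quasiconvex in $H$, and is separable in $H$ [Sc, Bu].

**(R2)** $G_1$ is hyperbolic [MS1]. The inclusions $H\to G_1$ and $G_1\to G$ extend continuously to the Gromov compactifications [M2, KS]. The boundary maps are called Cannon–Thurston maps. We write $j:\partial H\to\partial G_1$ for the first one; it is onto because $H$ is infinite and normal. A hyperbolic subgroup that has a Cannon–Thurston map is quasiconvex if and only if that map is injective [M3].

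**(R3)** A quasiconvex subgroup of a hyperbolic group has finite height [GMRS]. In particular, if it is infinite, it has finite index in its commensurator.

**(R4)** A subgroup of a hyperbolic group is quasiconvex if all its limit points are conical [Sw]. A point $z$ is *conical* if a sequence in the subgroup converges to $z$ within bounded distance of a geodesic ray.

**(R5)** The Scott–Swarup property holds when $H$ is free and $Q=\mathbb Z$ is generated by a fully irreducible outer automorphism [M3, KL].

The facts we need about the free factor graph are stated in Section 5.

## 2. Ladders and leaves

This section recasts known material: the sections of Mosher [Mo], the ladders of Mitra [M2], and the laminations of [M1, Bo, KS]. We include proofs in the form needed later.

Fix finite symmetric generating sets $S_H\subset S$ of $H$ and $G$. Let $d$ be the word metric on $G$, and give $Q$ the generating set $\pi(S)$. A constant is *uniform* if it depends only on these data.

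Each fibre $F_q=\pi^{-1}(q)$ is a copy of the Cayley graph of $H$, with metric $d_F(x,y)=|x^{-1}y|_H$. We have $d\le d_F$, and a bound on $d(x,y)$ gives a bound on $d_F(x,y)$ independent of the fibre.

Identify $\partial F_q$ with $\partial H$ using the left action of $H$. Left multiplication by $g\in G$ is an isometry between fibres, and it acts on $\partial H$ as conjugation by $g$ does. Right multiplication by $s\in S$ is a uniformly bi-Lipschitz map $F_q\to F_{q\pi(s)}$ inducing the identity on $\partial H$.

A *line* is an unordered pair $\ell=\{\xi,\eta\}$ of distinct points of $\partial H$. For each $q$, choose a geodesic $\ell_q\subset F_q$ with these endpoints, and order all these geodesics from $\xi$ to $\eta$. Their union is the *ladder* of $\ell$.

For $\zeta\in\partial H\setminus\ell$, let $\sigma^\ell_\zeta(q)\in\ell_q$ be a centre of the triangle $\xi\eta\zeta$ in $F_q$. The maps $\sigma^\ell_\zeta:Q\to G$ are the *standard sections* of $\ell$. Let $\rho$ be the fibrewise nearest-point retraction of $G$ onto the ladder.

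Fix $E\geq 1$ large compared with the hyperbolicity constant of $H$. For lines $\ell,\lambda$, consider the vertices of $F_q$ that lie within $E$ both of some geodesic representing $\ell$ and of some geodesic representing $\lambda$. The *overlap* $o_q(\ell,\lambda)$ is the diameter of this set, or $0$ if it is empty. Overlap is symmetric and $H$-invariant.

There are a uniform constant $c\geq1$ and a uniform function $B$ with the following properties.

- **(L1)** The standard sections and $\rho$ are $c$-Lipschitz.
- **(L2)** Every vertex of $\ell_q$ is within $d_F$-distance $c$ of some $\sigma^\ell_\zeta(q)$.
- **(L3)** If $\ell^k\to\ell$ and $\zeta\notin\ell$, then for each fixed $q$ we have $d_F(\sigma_\zeta^{\ell^k}(q),\sigma^\ell_\zeta(q))\le c$ for large $k$.
- **(L4)** Let $q,q'$ be equal or adjacent. If $x\le y$ in $\ell_q$, $y'\le x'$ in $\ell_{q'}$, and $d(x,x'),d(y,y')\le\kappa$, then $d_F(x,y)\le B(\kappa)$.
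- **(L5)** If $\ell$ and $\lambda=\{\xi',\eta'\}$ share an endpoint, then $o_q(\ell,\lambda)=\infty$. Otherwise $o_q(\ell,\lambda)$ differs from $d_F(\sigma^\ell_{\xi'}(q),\sigma^\ell_{\eta'}(q))$ by at most $c$.

Indeed, (L1) holds because quasi-isometries coarsely preserve centres of triangles. For (L2), every vertex is uniformly close to the centre of an ideal triangle, and one of its three ideal points projects near that vertex. Properties (L3) and (L5) follow from tree approximation. For (L4), right multiplication by a generator followed by projection is a uniform quasi-isometry $\ell_q\to\ell_{q'}$ preserving each end, so it is coarsely increasing.

A *$\kappa$-section* is a $\kappa$-Lipschitz map $\sigma:Q\to G$ with $\pi\sigma=\mathrm{id}$. Since $\pi$ is $1$-Lipschitz, $\sigma$ is a quasi-isometric embedding. It therefore induces a map $\partial\sigma:\partial Q\to\partial G$.

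**Lemma 2.1.** *Let $\sigma,\tau$ be $\kappa$-sections, let $p_0,p_1,\dots$ be a geodesic segment or ray in $Q$, and put $f(i)=d_F(\sigma(p_i),\tau(p_i))$. There are constants $\theta=\theta(\kappa)$ and $M(\kappa,b)$ such that:*

- *(a) $f(i)\le\theta$ whenever $f(0)+\theta\le i\le m-f(m)-\theta$.*
- *(b) If $f(m)\le b$, then $f(i)\le M(\kappa,b)$ whenever $f(0)+\theta\le i\le m$.*
- *(c) Suppose $(p_i)$ is a ray ending at $z$. If $\partial\sigma(z)=\partial\tau(z)$, then $f(i)\le\theta$ for all $i\ge f(0)+\theta$. Otherwise $f$ grows exponentially.*

*Proof.* (a) Join the corresponding endpoints of the two lifts of $p_0,\dots,p_m$ by geodesics. These have lengths at most $f(0)$ and $f(m)$. The resulting quadrilateral is $\delta'$-slim, with $\delta'$ depending only on $\kappa$.

Suppose $f(0)+\delta'<i<m-f(m)-\delta'$. Projecting to $Q$ shows that $\sigma(p_i)$ is not within $\delta'$ of either joining geodesic. So it is within $\delta'$ of some $\tau(p_k)$, and projecting again gives $|i-k|\le\delta'$. Hence $d(\sigma(p_i),\tau(p_i))\le(1+\kappa)\delta'$, which bounds $f(i)$.

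(b) The indices not covered by (a) satisfy $m-i\le b+\theta$. For these, $d(\sigma(p_i),\tau(p_i))\le b+2\kappa(b+\theta)$.

(c) If the lifted rays are asymptotic, then $f$ is bounded by the same projection argument, and we let $m\to\infty$ in (a). Otherwise the geodesics from $\sigma(p_i)$ to $\tau(p_i)$ pass within bounded distance of $\sigma(p_0)$. The path of length $f(i)$ joining these points in $F_{p_i}$ stays at distance at least $i$ from $\sigma(p_0)$. Now apply [BH, III.H.1.6]. ∎

For $z\in\partial Q$, let $\Lambda_z$ be the set of lines $\ell$ for which $\partial\sigma(z)$ is the same for all standard sections $\sigma$ of $\ell$. Different choices change a standard section by a bounded amount. So $\Lambda_z$ is well defined, and $g\Lambda_z=\Lambda_{\pi(g)z}$ for $g\in G$. In particular, $\Lambda_z$ is $H$-invariant. From now on, $\theta$ without an argument means $\theta(c)$.

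**Lemma 2.2** (cf. [M1, KS]).

- *(a) The set $\{(\ell,z):\ell\in\Lambda_z\}$ is closed.*
- *(b) If $z\ne z'$, then $\Lambda_z\cap\Lambda_{z'}=\emptyset$.*
- *(c) For $\xi\neq\eta$, we have $j(\xi)=j(\eta)$ if and only if $\{\xi,\eta\}\in\Lambda_z$ for some $z\in\partial Q_1$.*

*Proof.* (a) Let $\ell^k\in\Lambda_{z_k}$ with $(\ell^k,z_k)\to(\ell,z)$. After passing to a subsequence, rays from $1$ to $z_k$ converge to a ray from $1$ to $z$. Let $f$ be the distance function of two standard sections of $\ell$ along this ray. By (L3) and Lemma 2.1(c), $f(i)\le\theta+2c$ for $i\ge f(0)+2c+\theta$. So $\ell\in\Lambda_z$.

(b) Suppose $\ell$ lies in both sets. Any two of its standard sections stay boundedly far apart over a geodesic from $z$ to $z'$. By Lemma 2.1(a) they are $\theta$-close over every vertex of that geodesic. This contradicts (L2).

(c) If $Q_1$ is finite, neither condition ever holds. Otherwise, the standard sections for $G_1$ are restrictions of those for $G$, and a ray in $Q_1$ is at bounded distance from a ray in $Q$. By Lemma 2.1(c), the two extensions define the same set $\Lambda_z$ for $z\in\partial Q_1$. So we may assume $G_1=G$. Put $\ell=\{\xi,\eta\}$.

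Suppose $\ell\in\Lambda_z$. Let $\omega$ be the common value of $\partial\sigma(z)$, and let $(p_i)$ be a ray from $1$ to $z$. By (L2), there are standard sections $\sigma_k$ with $\sigma_k(1)\to\xi$. The uniform quasigeodesic rays $i\mapsto\sigma_k(p_i)$ all end at $\omega$. They leave every bounded set as $k\to\infty$, because
$$d(1,\sigma_k(p_i))\ge\max\{i,\ d(1,\sigma_k(1))-ci\}.$$
Thus $\sigma_k(1)\to\omega$, and $j(\xi)=\omega$. Likewise $j(\eta)=\omega$.

Conversely, suppose $j(\xi)=j(\eta)=\omega$. Take $a_n,b_n\in\ell_1$ tending to $\xi,\eta$, and join them by geodesics $\gamma_n$ in $G$. Then the sets $\gamma_n$ converge to $\omega$. The ladder is a Lipschitz retract, hence quasiconvex, so $\rho$ moves points of $\gamma_n$ a bounded distance.

Fix a standard section $\sigma$. For large $n$ we have $a_n<\sigma(1)<b_n$. So there are consecutive points $y,y'$ of $\rho(\gamma_n)$ with $y\le\sigma(\pi y)$ and $\sigma(\pi y')\le y'$. By (L4), $y$ is within $B(c)$ of $\sigma(Q)$. Hence $\omega=\partial\sigma(z_\sigma)$ for some $z_\sigma\in\partial Q$. Asymptotic lifted rays project to asymptotic rays, so $z_\sigma$ does not depend on $\sigma$. ∎

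**Lemma 2.3.** *If $K$ is quasiconvex in $G_1$ but not in $G$, there are $z\in\partial Q\setminus\partial Q_1$ and $\ell\in\Lambda_z$ with $j(\ell)\subset\partial K$.*

*Proof.* By (R2), the map $\partial G_1\to\partial G$ identifies two distinct points $j(\xi),j(\eta)$ of $\partial K$. So $\partial H\to\partial G$ identifies $\xi$ and $\eta$. Apply Lemma 2.2(c) first to $G$ and then to $G_1$. ∎

## 3. From leaves to invariant subgroups

The first lemma is a variant of an argument of Scott recorded in [BFH].

**Lemma 3.1.** *Let $L\le H$ be finitely generated, and let $L'=tLt^{-1}$ with $t\in G$. If $L'\le L$, then $L'=L$. If $L'\preceq L$, then $L\preceq L'$.*

*Proof.* Put $J=L\cap L'$ and $k=[L':J]<\infty$. It suffices to show that $[L:J]\le k$. The group $J$ is finitely generated, hence separable in $H$. If $[L:J]>k$, then in the quotient of $H$ by some characteristic finite-index subgroup the images satisfy $[\bar L:\bar J]>k\ge[\bar L':\bar J]$. But $t$ induces an automorphism of this quotient, so $|\bar L|=|\bar L'|$. This is a contradiction. ∎

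A set is *$e$-connected* if any two of its points are joined by a chain in the set with steps of length at most $e$.

**Lemma 3.2.** *Let $P\le H$, and let $W\subset F_q$ be an $e$-connected union of at most $\nu$ orbits of $P$. For each $x\in W$, the set $W$ lies within $e\nu$ of $Px$, and $x^{-1}Px$ is generated by elements of $H$-length at most $2e\nu$.*

*Proof.* Join points of $W$ at distance at most $e$. The quotient of this graph by $P$ is connected and has at most $\nu$ vertices. So $W$ lies within $e(\nu-1)$ of $Px$.

Given $h\in P$, take a chain in $W$ from $x$ to $hx$ and approximate its points by points of $Px$. This writes $h$ as a product of elements $g\in P$ with $|x^{-1}gx|_H=d_F(x,gx)\le2e\nu$. ∎

Fix an integer $C>\theta+c$, and put $D=4E|S_H|^C$. Let $\mathcal R$ be the family of infinite subgroups $L\le H$ such that

- $\pi(N_G(L))$ is infinite, and
- some $G$-conjugate of $L$ is generated by elements of $H$-length at most $D$.

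Thus $\mathcal R$ is a finite union of $G$-conjugacy classes of finitely generated subgroups. By (R3), no member of $\mathcal R$ is quasiconvex in $G$.

**Proposition 3.3.** *Let $\Lambda\subset\Lambda_z$ be closed and $H$-invariant, and let $\ell\in\Lambda$. Let $\chi$ be a locally constant $H$-equivariant map from $\Lambda$ to an $H$-set. Then there is $L\in\mathcal R$ fixing $\chi(\ell)$ such that $z$ is a conical limit point of $\pi(N_G(L))$.*

*Proof.* Let $(p_n)$ be a geodesic ray from $1$ to $z$. Let $\sim_n$ be the equivalence relation on $\Lambda$ generated by the pairs with $o_{p_n}(\lambda,\lambda')\ge C$. It is $H$-invariant. Its classes are open, because nearby lines have large overlap. Let $L_n$ be the stabilizer in $H$ of the class of $\ell$.

*Step 1. Every locally constant equivariant map $\psi$ on $\Lambda$ is constant on $\sim_n$-classes for all large $n$.*

We first show that, for $\lambda,\lambda'\in\Lambda$,
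$$o_{p_n}(\lambda,\lambda')\ge C\quad\Longrightarrow\quad o_1(\lambda,\lambda')\ge n-\theta-c.\tag{1}$$
This is clear if the lines share an endpoint. Otherwise, let $f$ be the distance function of the two standard sections of $\lambda$ given by the endpoints of $\lambda'$. By (L5), $f(n)\ge C-c>\theta$. Since $\lambda\in\Lambda_z$, Lemma 2.1(c) forces $n<f(0)+\theta$. Applying (L5) again gives (1).

If Step 1 fails, (1) provides $\lambda_k,\lambda_k'\in\Lambda$ with $\psi(\lambda_k)\ne\psi(\lambda_k')$ and $o_1(\lambda_k,\lambda_k')\to\infty$. Translate each pair by $H$ so that the two lines fellow-travel along longer and longer segments centred at $1$. After passing to a subsequence, both sequences converge to the same line, which lies in $\Lambda$. This contradicts local constancy of $\psi$.

*Step 2. The group $L_n$ is infinite. For any vertex $x_n\in\ell_{p_n}$, the group $x_n^{-1}L_nx_n$ is generated by elements of $H$-length at most $D$.*

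Let $Y$ be the $\sim_n$-class of $\ell$. Let $W\subset F_{p_n}$ consist of the vertices of all geodesics representing lines in $Y$. Then $W$ is infinite and $L_n$-invariant. By the definition of $\sim_n$, it is $2E$-connected.

For each $x\in W$, choose a segment of length $C$ that starts at $x$ and lies in one of these geodesics. Label $x$ by the word in $S_H$ that this segment spells. Suppose $x,x'$ have the same label, coming from lines $\lambda,\lambda'\in Y$. Then $h=x'x^{-1}\in H$ carries the first segment to the second, so $o_{p_n}(h\lambda,\lambda')\ge C$. Hence $hY=Y$, that is, $h\in L_n$.

So $W$ consists of at most $|S_H|^C$ orbits of $L_n$. It follows that $L_n$ is infinite, and Lemma 3.2 gives the bound on generators.

*Step 3. Conclusion.*

By Step 2, the group $x_n^{-1}L_nx_n$ is the same for all $n$ in some infinite set $\mathcal N$. By Step 1 applied to $\chi$, we can fix $m\in\mathcal N$ such that $L=L_m$ fixes $\chi(\ell)$.

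Now apply Step 1 to the map sending a line to its $\sim_m$-class. It gives $L_n\le L$ for all large $n$. For large $n\in\mathcal N$, the element $t_n=x_nx_m^{-1}$ therefore satisfies
$$t_nLt_n^{-1}=L_n\le L.$$
By Lemma 3.1, $t_n\in N_G(L)$. Finally, $\pi(t_n)=p_np_m^{-1}$ is at distance $m$ from $p_n$. So $z$ is a conical limit point of $\pi(N_G(L))$, and $L\in\mathcal R$. ∎

**Proposition 3.4.** *Let $K$ be quasiconvex in $G_1$, and let $z\in\partial Q\setminus\partial Q_1$. Suppose $j(\ell)\subset\partial K$ for some $\ell\in\Lambda_z$. Then there is $L\in\mathcal R$ with $L\preceq K$ such that $z$ is a conical limit point of $\pi(N_G(L))$.*

*Proof.* By Lemma 2.2(b) and (c), $j$ maps $\Lambda_z$ continuously into the space of pairs of distinct points of $\partial G_1$. For $\lambda\in\Lambda_z$, put
$$\chi(\lambda)=\{hK : h\in H,\ j(\lambda)\subset h\,\partial K\}.$$
This map is $H$-equivariant.

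By quasiconvexity, there is $R$ such that any geodesic in $G_1$ with endpoints $j(\lambda)$ lies within $R$ of every coset in $\chi(\lambda)$. Only boundedly many cosets meet a ball of radius $R$, so $|\chi|$ is bounded.

For $\lambda'$ near $\lambda$, these geodesics all meet a fixed ball. So only finitely many cosets occur in the sets $\chi(\lambda')$. Since each $h\,\partial K$ is closed, $\chi(\lambda')\subset\chi(\lambda)$ for all $\lambda'$ sufficiently near $\lambda$.

Let $\Lambda\subset\Lambda_z$ be the set where $|\chi|$ attains its maximum, which is positive. Then $\Lambda$ is closed and $H$-invariant, and $\chi$ is locally constant on it. Proposition 3.3 gives $L\in\mathcal R$ that preserves a nonempty finite set of cosets, with $z$ conical for $\pi(N_G(L))$. If $hK$ is one of these cosets, then $h^{-1}Lh\preceq K$. Conjugating by $h\in H$ does not change $\pi(N_G(L))$. ∎

## 4. Proofs of Theorem A and Corollary C

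**Lemma 4.1.** *If $K\le G$, the group $K\cap H$ is finitely generated, and $Q_1=\pi(K)$ is quasiconvex, then $K$ is quasiconvex in $G_1$.*

*Proof.* We use the retraction argument of [M2]. The group $K$ has a finite symmetric generating set $S_K$, and $S_H\cup S_K$ generates $G_1$. For $q\in Q_1$, the set $K\cap F_q$ is a left translate of $K\cap H$. By (R1) it is quasiconvex in $F_q$, with a constant independent of $q$.

Right multiplication by $s\in S_K$ is a quasi-isometry $F_q\to F_{q\pi(s)}$, with constants independent of $q$, taking $K\cap F_q$ onto $K\cap F_{q\pi(s)}$. It therefore coarsely commutes with nearest-point projection to these sets. These projections are also coarsely Lipschitz on each fibre. Together they give a Lipschitz retraction $G_1\to K$. ∎

**Proof of Theorem A(1).** The relation $\preceq$ is a preorder. By Lemma 3.1, a strictly descending chain in $\mathcal R$ contains no two conjugate subgroups. So such chains have bounded length, and every member of $\mathcal R$ lies above a minimal one.

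Let $L\in\mathcal R$ be minimal, and let $A$ be its commensurator in $G$. Then $\pi(A)$ is infinite. By (R1) and (R3), $L$ has finite index in $A\cap H$. Minimality gives:

$(*)$ *If $L'\in\mathcal R$ and $L'\preceq A$, then $L'$ is commensurable with $L$, and hence $N_G(L')\le A$.*

*The groups $A$ obtained in this way are exactly the atoms.* Lemma 2.3 and Proposition 3.4, with $Q_1=1$, show that every finitely generated $K\le H$ that is not quasiconvex in $G$ virtually contains a member of $\mathcal R$. If $K\le L$, then $(*)$ shows that $K$ has finite index in $L$. So $L$ is minimally distorted.

Conversely, a minimally distorted subgroup virtually contains a minimal member of $\mathcal R$. Their intersection is finitely generated and not quasiconvex, so the two groups are commensurable. In particular, there are finitely many conjugacy classes of atoms.

*The group $\pi(A)$ is quasiconvex in $Q$.* This is clear if it is virtually cyclic, so assume it is nonelementary. Let
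$$Z=\{z\in\partial Q:\ \ell\subset\partial L\text{ for some }\ell\in\Lambda_z\}.$$
This set is nonempty by Lemma 2.3. It is $\pi(A)$-invariant, because $A$ preserves $\partial L\subset\partial H$. It is closed by Lemma 2.2(a), because $L$ acts cocompactly on the pairs of distinct points of $\partial L$. Hence $Z$ contains the limit set of $\pi(A)$.

Apply Proposition 3.4 with $K=L$ and $Q_1=1$. Together with $(*)$, it shows that every point of $Z$ is a conical limit point of $\pi(A)$. Now use (R4).

*The group $A$ is quasiconvex in $G$.* Put $Q_1=\pi(A)$. By Lemma 4.1, $A$ is quasiconvex in $G_1$. Suppose it is not quasiconvex in $G$. Then Lemma 2.3 and Proposition 3.4 give $L'\in\mathcal R$ with $L'\preceq A$ such that $\pi(N_G(L'))$ has a limit point outside $\partial Q_1$. This contradicts $(*)$.

So $A\cap H$, $A$ and $\pi(A)$ are infinite hyperbolic groups. Since $A\cap H$ is commensurable with the minimally distorted group $L$, this extension has the Scott–Swarup property. ∎

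**Proof of Theorem A(2).** By (R1), the case $K\le H$ is the case $Q_1=1$.

(a)⇒(c). Lemma 2.3 and Proposition 3.4 give $L_0\in\mathcal R$ with $L_0\preceq K$, and elements $t_n\in N_G(L_0)$ with $\pi(t_n)\to z\notin\partial Q_1$. Choose a minimal $L\preceq L_0$ in $\mathcal R$, and let $A$ be its commensurator. Each atom $A_n=t_nAt_n^{-1}$ satisfies $A_n\cap H\preceq L_0\preceq K$.

The limit set of $\pi(A)$ has at least two points. By the convergence property, one of them, say $w$, satisfies $\pi(t_n)w\to z$ along a subsequence. So for some $n$ the limit set of $\pi(A_n)$ is not contained in $\partial Q_1$. For this $n$ we have $A_n\not\preceq K$.

(c)⇒(b). There are infinitely many distinct cosets $aK$ with $a\in A$. Each $aKa^{-1}$ contains a finite-index subgroup of the infinite group $A\cap H$. So any finitely many of these conjugates have infinite intersection.

(b)⇒(a). This is (R3). ∎

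**Proof of Corollary C.** Part 1 follows from Lemma 4.1 and Theorem A.

For part 2, a pair $(L,t)$ as in the statement shows that $K$ has infinite height, using the cosets $t^iK$. Conversely, if $K$ is not quasiconvex, there is $L_0\in\mathcal R$ with $L_0\preceq K$. Let $L\le K$ be a characteristic finite-index subgroup of $L_0$. An infinite subgroup of a hyperbolic group contains an element of infinite order, so a suitable $t\in N_G(L_0)$ exists.

For part 3, run Kapovich's procedure [Ka], which halts exactly when $K$ is quasiconvex. In parallel, search for a finite set $X\subset K$ and an element $t\in G$ such that $t^{\pm1}Xt^{\mp1}\subset\langle X\rangle$, and such that $\pi(t)$ and some element of $X$ have infinite order. The search is effective because the word and order problems are solvable in hyperbolic groups. By part 2, exactly one of the two procedures halts. ∎

## 5. The converse

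Until the last part of this section, $H$ is free. Its rank is at least $3$: an automorphism of $\mathbb F_2$ preserves the conjugacy class of the commutator of a basis up to inversion, which would give $\mathbb Z^2\le G$.

Take $S_H$ to be a basis together with its inverses. The fibres are then trees, and the geodesics $\ell_q$ and the standard sections are canonical. Write $\|h\|_q$ for the translation length of $h$ on $F_q$, and $|I|$ for the length of a segment $I$. The map $q\mapsto F_q$ is an orbit map to Outer space.

Projectivized Outer space is compactified by projective classes of nonzero length functions $\|\cdot\|_T$ of $\mathbb R$-trees. The *dual lamination* of such a tree is
$$\mathcal L(T)=\bigcap_{\varepsilon>0}\overline{\big\{\{h^{-\infty},h^{+\infty}\}: h\ne1,\ \|h\|_T<\varepsilon\big\}}.$$
It is nonempty when $T$ lies in the boundary [CHL]. A boundary tree is *arational* if no line of $\mathcal L(T)$ lies in the boundary of a proper free factor.

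**(R6)** The free factor graph $\mathcal{FF}$ is hyperbolic [BF]. If a sequence in Outer space converges projectively to an arational tree $T$, its projection to $\mathcal{FF}$ converges to a point of $\partial\mathcal{FF}$. Two arational trees give the same point exactly when their dual laminations agree. This is due to Bestvina–Reynolds [BR] and, independently, Hamenstädt.

The first step shows that a sufficiently distorted segment has enough self-overlaps to generate a finite-index subgroup.

**Lemma 5.1.** *Assume the Scott–Swarup property. For each integer $C_1\ge1$ there is a constant $a$ with the following property. If $I=[x,y]$ is a segment between vertices of a fibre and $|I|>a\,d(x,y)+a$, then*
$$X=\{g\in H:|I\cap gI|\ge C_1\}$$
*generates a finite-index subgroup of $H$.*

*Proof.* We will take $a\ge2C_1$. Let $P=\langle X\rangle$, and let $W$ be the vertex set of $PI$. It is $1$-connected.

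Every vertex of $I$ is the start of a subsegment of $I$ of length $C_1$, in one direction or the other. If two such subsegments spell the same word, an element of $X$ carries one to the other. So $W$ has at most $\nu=|S_H|^{C_1}$ orbits under $P$.

By Lemma 3.2, $x^{-1}Px$ belongs to a finite list of finitely generated subgroups depending only on $C_1$, and $x^{-1}y$ is within $d_F$-distance $\nu$ of $x^{-1}Px$. The infinite-index members of this list are undistorted in $G$. So if $P$ has infinite index, then $|I|=|x^{-1}y|_H\le a\,d(x,y)+a$, for some $a$ depending only on $C_1$. ∎

For convex cocompact $Q$, the next statement follows from work of Dowdall, Kapovich and Taylor [DKT]. Here we must prove it without that hypothesis.

**Proposition 5.2.** *Assume the Scott–Swarup property. If $q_n\to z\in\partial Q$ and $F_{q_n}$ converges projectively to $T$, then $\mathcal L(T)\subset\Lambda_z$.*

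*Proof.* After passing to a subsequence, geodesics $\gamma_n$ from $1$ to $q_n$ converge to a ray $(p_i)$ ending at $z$. Let $\ell=\{\xi,\eta\}\notin\Lambda_z$. By Lemma 2.1(c), $\ell$ has standard sections $\sigma_-,\sigma_+$ whose distance function $f$ along this ray grows exponentially.

For a standard section $\sigma$ of $\ell$, let $\bar\sigma(q)$ be the point of $[\sigma_-(q),\sigma_+(q)]\subset\ell_q$ nearest to $\sigma(q)$. This is the median of three $c$-sections. Quasi-isometries of trees coarsely preserve medians, so $\bar\sigma$ is a $\kappa$-section for a uniform $\kappa$. Fix an integer $M\ge M(\kappa,B(\kappa))$, and put $C_1=2M+2$.

We have $d(\sigma_-(p_i),\sigma_+(p_i))\le f(0)+2ci$, while $f(i)$ grows exponentially. So we can fix $i\ge f(0)+\theta(\kappa)$ such that Lemma 5.1 applies to
$$I=[\sigma_-(p),\sigma_+(p)],\qquad p=p_i.$$
Consider any $n$ large enough that $\gamma_n$ begins with $p_0,\dots,p_i$, and write $q=q_n$. For a segment $J\subset F_p$, define
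$$J^q=\bigcap\{\lambda_q:\ \lambda\text{ is a line with }J\subset\lambda_p\}.$$
This is a version of the "double sharp" operation of Handel and Mosher. It is $H$-equivariant and preserves inclusions.

*Claim 1. If $J\subset I$ has length $C_1$, then $J^q\ne\emptyset$.*

Let $\mu$ be a standard section of $\ell$ through the midpoint of $J$. We show that $\bar\mu(q)\in J^q$.

Let $\lambda=\{\xi',\eta'\}$ satisfy $J\subset\lambda_p$. Label its endpoints so that $\xi'$ is on the same side of $J$ as $\xi$. Suppose $\xi'\ne\xi$, and put $\alpha=\sigma^\ell_{\xi'}$.

Over $p$, the section $\bar\alpha$ precedes $\bar\mu$ by more than $M$. Over $p_0$, they are at most $f(0)$ apart. By Lemma 2.1(b), they are more than $B(\kappa)$ apart over every vertex of $\gamma_n$ from $p$ onwards. By (L4), their order never changes along that part of $\gamma_n$. Thus $\bar\alpha(q)<\bar\mu(q)$. Since retraction onto an interval is monotone, $\alpha(q)<\bar\mu(q)$.

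So in $F_q$ the point $\xi'$ lies in the same direction from $\bar\mu(q)$ as $\xi$ does. This also holds trivially if $\xi'=\xi$. Symmetrically, $\eta'$ lies in the same direction as $\eta$. Hence $\bar\mu(q)\in\lambda_q$.

*Claim 2. If the axis of $h\in H\setminus\{1\}$ in $F_p$ contains $I$, then $\operatorname{diam}I^q\le|I|\,\|h\|_q$.*

Put $\lambda=\{h^{-\infty},h^{+\infty}\}$ and $k=|I|$. Choose $\zeta\in\partial H$ whose projection to $\lambda_p$ is the first endpoint of $I$ in the direction of translation. Since $\|h\|_p\ge1$, the line $\lambda'=\{\zeta,h^k\zeta\}$ satisfies $I\subset\lambda'_p$. Therefore
$$I^q\subset\lambda_q\cap\lambda_q'=[\sigma^\lambda_\zeta(q),\,h^k\sigma^\lambda_\zeta(q)].$$
This segment has length $k\|h\|_q$, which proves the claim.

Now let $X$ be the set given by Lemma 5.1; it does not depend on $n$. For $g\in X$, apply Claim 1 to a subsegment of $I\cap gI$. It gives $I^q\cap gI^q\ne\emptyset$. So $g$ moves each point of $I^q$ by at most $2\operatorname{diam}I^q$.

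Since $\langle X\rangle$ has finite index, it contains an element $u$ with $\|u\|_T>0$. Write $u$ as a product of $w$ elements of $X$. By Claim 2, every $h$ whose axis in $F_p$ contains $I$ satisfies
$$\|u\|_{q_n}\le 2w|I|\,\|h\|_{q_n}.$$
Rescaling and letting $n\to\infty$ gives $\|h\|_T\ge\|u\|_T/(2w|I|)$. This positive lower bound is independent of $h$. The lines containing $I$ in $F_p$ form a neighbourhood of $\ell$, so $\ell\notin\mathcal L(T)$. ∎

**Proof of Theorem B.** The implication (1)⇒(2) is trivial.

Suppose (3) fails. Then some infinite-order element of $Q$ preserves the conjugacy class of a nontrivial proper free factor. This element fixes a vertex of $\mathcal{FF}$, so (4) fails. The free factor has infinite index in its normalizer, so (2) fails by (R3). Thus (2)⇒(3) and (4)⇒(3).

(3)⇒(1). Let $K\le H$ be finitely generated and not quasiconvex in $G$. Take $L$ and $t$ from Corollary C(2). The group $H\rtimes\langle t\rangle$ is hyperbolic by (R2), and $L$ is not quasiconvex in it by (R3). By (R5), $L$ has finite index in $H$. Hence so does $K$.

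(1)⇒(4). Let $q_n\to z\in\partial Q$, and pass to a subsequence along which $F_{q_n}$ converges projectively to a tree $T$. The map $Q\to\mathrm{Out}(H)$ has finite kernel, because the centralizer of $H$ in $G$ is finite. Since $\mathrm{Out}(H)$ acts properly on projectivized Outer space, $T$ lies in the boundary. By Proposition 5.2,
$$\emptyset\ne\mathcal L(T)\subset\Lambda_z.$$
A proper free factor is quasiconvex in $G$, so by (R2) and Lemma 2.2(c) its boundary contains no line of $\Lambda_z$. Hence $T$ is arational.

Fix a vertex $v\in\mathcal{FF}$. By (R6), every sequence $q_n\to z$ has a subsequence along which $q_nv$ converges to a point of $\partial\mathcal{FF}$. By (R6) and Lemma 2.2(b), limits arising from distinct points $z$ are distinct. Compactness of $Q\cup\partial Q$ now gives two facts.

- $d_{\mathcal{FF}}(v,qv)\to\infty$ as $|q|\to\infty$.
- There is $b$ such that the Gromov product $(qv\,|\,q'v)_v$ is at most $b$ whenever $1$ is the midpoint of a geodesic from $q$ to $q'$.

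For the second fact, a sequence of counterexamples would have $|q_n|=|q_n'|\to\infty$. It would subconverge to two distinct points of $\partial Q$, whose associated limits in $\partial\mathcal{FF}$ coincide.

Let $\delta$ be a four-point hyperbolicity constant for $\mathcal{FF}$. Choose $k$ such that $d_{\mathcal{FF}}(v,qv)\ge2b+2\delta+1$ whenever $|q|=k$. For a geodesic $u_0,u_1,\dots$ in $Q$, put $v_i=u_{ik}v$. Then
$$d_{\mathcal{FF}}(v_i,v_{i+1})\ge2b+2\delta+1,\qquad (v_{i-1}\,|\,v_{i+1})_{v_i}\le b.$$
Induction using the four-point inequality gives $(v_0\,|\,v_{i+1})_{v_i}\le b+\delta$. Hence $d_{\mathcal{FF}}(v_0,v_{i+1})\ge d_{\mathcal{FF}}(v_0,v_i)+1$. The orbit map is also Lipschitz, so it is a quasi-isometric embedding.

*The general case.* Now let $H$ be arbitrary. The Scott–Swarup property is unaffected by replacing $H$ with a finite-index subgroup that is normal in $G$. So the "if" direction follows from the free case and [DKL].

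Conversely, assume the Scott–Swarup property. By (R1) and the Kurosh theorem, $H$ has a characteristic finite-index subgroup $H_0$ that is a free product of closed orientable surface groups and a free group. If $H_0$ is free, apply (1)⇒(4).

Otherwise we argue as in [DT3]. Let $\Sigma$ be a surface factor of $H_0$. By uniqueness of the Grushko decomposition, a finite-index subgroup of $G$ preserves its $H_0$-conjugacy class. So $\Sigma$ has infinite index in its normalizer and is not quasiconvex. It therefore has finite index in $H_0$, which forces $\Sigma=H_0$. Then $G/H_0$ is convex cocompact by [FM, Theorem 1.2] and [KeL]. ∎
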